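# A short proof of the solvability of the isomorphism problem for hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an elementary proof of the theorem of Dahmani and Guirardel that the isomorphism problem is solvable for all hyperbolic groups, with or without torsion. We show that isomorphic hyperbolic groups admit an isomorphism of effectively bounded length, so the algorithm is a finite search. The proof uses no JSJ decomposition, no ℝ-trees, no algorithm for solving equations and no algorithm for detecting splittings.

## 1. Introduction

**Theorem 1** (Dahmani–Guirardel [DG2]). *There is an algorithm that takes finite presentations of two hyperbolic groups and decides whether the groups are isomorphic.*

**Previous work.** Sela [Se] treated rigid torsion-free hyperbolic groups, and Dahmani and Groves [DGr] all torsion-free ones. The general proof in [DG2] combines the Rips machine, the solution of equations with rational constraints [DG1], Gerasimov's algorithm for counting ends, a special JSJ decomposition with a recognition algorithm for its flexible vertices, and generators of mapping class groups. Barrett [Ba] and Dahmani–Touikan [DT] later found other ways to compute JSJ decompositions, but I know of no earlier proof that avoids them. Explicit bounds were known for subclasses, such as virtually free groups [SW] and hyperbolic graphs of free groups with cyclic edge groups [SK].

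**What is new.** A *peripheral structure* on a group is a finite list of finite tuples of its elements. An isomorphism $(G,\mathcal P)\to(H,\mathcal Q)$ must send each tuple of $\mathcal P$ to a conjugate of the corresponding tuple of $\mathcal Q$. We prove the following bound directly.

**Theorem 2.** *There is a function $F$, a tower of exponentials of fixed height, with the following property. Let $(G,\mathcal P)$ and $(H,\mathcal Q)$ be given by presentations and words of total length at most $n$, and suppose both word metrics are $n$-hyperbolic. If $(G,\mathcal P)\cong(H,\mathcal Q)$, then there is such an isomorphism $\varphi$ for which $\varphi$ and $\varphi^{-1}$ send each generator to a word of length at most $F(n)$.*

Theorem 1 follows by taking $\mathcal P$ and $\mathcal Q$ empty. From a presentation of a hyperbolic group one can compute a hyperbolicity constant and a solution of the word problem [Pa]. So compute $n$, list all pairs of maps on generators of length at most $F(n)$, and test whether some pair defines mutually inverse homomorphisms.

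With the conjugator bound in §2, Theorem 2 also solves the marked isomorphism problem and the Whitehead problem of [DG2]. We do not reprove the separate result of [DG2] on computing generators of $\mathrm{Aut}(G)$.

**The idea.** An isomorphism sends the triangles of a presentation of $G$ to long thin triangles in $H$. We zip these up from their corners, keeping the unzipped legs at a common length $l$, and let $l$ decrease. After suitable Dehn twists, every stage is a presentation of bounded size. There are boundedly many such presentations, and a repetition gives an automorphism that lets us skip the stages in between.

**Credit.** Zipping is a geometric version of Plandowski's method for word equations [Pl]; compare the narrowing of systems of isometries in [GLP]. Lemma 5 is an analogue of Bulitko's bound on the exponent of periodicity, used in [Ma]. Lemma 6 is the theorem of Rips and Sela [RS] on canonical representatives, essentially in the form given in [DG1]. We prove it using their slices and a shorter construction of cylinders. Applying it to a presentation complex goes back to Delzant [De]. Slide moves serve a similar purpose here and in [DG2].

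## 2. Conventions and quoted facts

*Bounded* means at most a function of $n$. In each lemma, the bounds in the conclusion depend only on those in the hypotheses. Every bound arises from earlier ones by a fixed composition of polynomials and exponentials that can be read off from the proof. This gives the stated form of $F$.

Write $(x|y)_v=\frac12(d(v,x)+d(v,y)-d(x,y))$. A metric is *$\delta$-hyperbolic*, for an integer $\delta\ge1$, if
$$(x|z)_v\ge\min\{(x|y)_v,(y|z)_v\}-\delta$$
always holds. We use three standard facts.

**(F1)** A graph that is quasi-isometric, with bounded constants, to a graph with bounded hyperbolicity constant also has bounded hyperbolicity constant [BH, III.H.1.9].

**(F2)** A finite group acting on a $\delta$-hyperbolic graph moves some vertex by $O(\delta)$ [BH, III.Γ.3.3]. By thinness of quadrilaterals, an isometry moving both ends of a geodesic by at most $D$ moves all its points by $O(D+\delta)$.

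**(F3)** Consider cocompact actions of a group $\Gamma$ on trees, without inversions and with finite edge stabilizers. An *elementary collapse* collapses the orbit of an edge $e=[w,v]$ with $\Gamma_e=\Gamma_w$ and $v\notin\Gamma w$. A tree is *reduced* if it admits none. Two reduced trees with the same elliptic subgroups are related by finitely many *slides*. A slide is the inverse of an elementary collapse followed by an elementary collapse, and creates no new edge stabilizers.

For (F3) see [Fo, Theorem 1.1] with [CF, Corollary 3.5] or [GL, Theorem 7.2]. Their "non-ascending" hypothesis holds here: an elliptic subgroup is finite or fixes a unique vertex, so no hyperbolic element conjugates it properly into itself.

By (F2), finite subgroups of $G$ and $H$ have bounded order. Also, conjugate tuples $P$ and $\kappa^{-1}P\kappa$ of bounded total length have a bounded conjugator. Indeed, the tuples $v^{-1}Pv$, for $v$ on a geodesic $[1,\kappa]$, are bounded, and they are distinct if $\kappa$ is shortest.

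In §§3–7, $\Gamma$ is a group whose finite subgroups have order at most a bounded number $b$, and $\mathcal P$ is a peripheral structure on $\Gamma$ with boundedly many entries.

## 3. Models and the pigeonhole principle

A *bounded model* is a connected graph with an action of $\Gamma$ such that:

- vertex stabilizers are finite and there are boundedly many orbits of edges;
- its fundamental group is normally generated by loops of bounded length;
- each tuple of $\mathcal P$ moves some vertex a bounded distance.

For bounded models with base vertices $o,o'$, write $K\preceq K'$ if there are $\alpha\in\mathrm{Aut}(\Gamma,\mathcal P)$ and a bounded $C$ with
$$d_{K'}(o',\alpha(\gamma)o')\le C\,d_K(o,\gamma o)+C\qquad(\gamma\in\Gamma).$$
Write $K\approx K'$ if the inequality also holds with the two distances exchanged. Orbits are boundedly dense and inner automorphisms are allowed, so the base vertices do not matter. We may compose a bounded number of these relations. The next lemma removes that restriction for $\approx$.

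**Lemma 3.** *If $K_0\approx K_1\approx\dots\approx K_m$ are bounded models, with all bounds uniform, then $K_0\approx K_m$ with a bound independent of $m$.*

*Proof.* Let every vertex of a bounded model $K$ be within $N$ of $\Gamma o$, and put $S=\{\gamma:d(o,\gamma o)\le2N+1\}$. Valences and stabilizers are bounded, so $|S|$ is bounded. Replacing each vertex of a path by a nearest point of $\Gamma o$ shows that $S$ generates $\Gamma$, and
$$|\gamma|_S\le d(o,\gamma o)+1,\qquad d(o,\gamma o)\le(2N+1)|\gamma|_S.\tag{1}$$
The same replacement, applied to a product of conjugates of bounded loops, shows that the relations of bounded length present $\Gamma$ on $S$. Each tuple of $\mathcal P$ is conjugate to a tuple of bounded words in $S$. Call the abstract presentation, together with a choice of these words, the *type* of $K$.

There are boundedly many types. If $K$ and $K'$ have the same type, the bijection between their generators extends to an element of $\mathrm{Aut}(\Gamma,\mathcal P)$, so $K\approx K'$ by (1). Whenever two terms of the chain have the same type, delete the terms between them. Eventually each type occurs at most twice, and the chain has bounded length. ∎

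## 4. Zipping

A *split model* is a bounded model with an invariant subgraph containing all vertices. The components of this subgraph are called *pieces*. We require that collapsing each piece to a point gives a tree, and that each tuple of $\mathcal P$ moves some vertex a bounded distance within its piece.

A *system* consists of the following data.

- The universal cover $X$ of a finite 2-complex with fundamental group $\Gamma$, all of whose 2-cells are triangles.
- An invariant subcomplex $A$ containing all vertices. Its cells are called *frozen*. For each tuple of $\mathcal P$, some vertex $x$ is joined to $\gamma x$ by a frozen edge for every entry $\gamma$.
- An equivariant map $f$ from the 1-skeleton $X^1$ to a $\Gamma$-graph $Y$ with finite edge stabilizers. It sends edges to reduced edge paths, possibly trivial, and boundaries of unfrozen triangles to null-homotopic loops.

We require that the number of orbits of cells, and the lengths of the images of frozen edges, are at most a bounded number $N$. Other edges may have arbitrarily long images.

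**Proposition 4.** *Given a system, there are a split model $K\approx X^1$ and an equivariant map $K\to Y$ that sends each edge of each piece to a path of bounded length. If $Y$ is a tree and $f$ is constant on frozen edges, we can arrange that the stabilizer of each piece fixes a vertex of $Y$.*

*Proof.* **Minimizing.** A *competitor* of $f$ is a map $X^1\to Y$ that is $\alpha$-equivariant for some $\alpha\in\mathrm{Aut}(\Gamma,\mathcal P)$, is reduced on edges and null-homotopic on unfrozen triangles, and agrees on each component of $A$ with a translate of $f$. Choose a competitor for which the total length of the images of edges, one from each orbit, is least. Precomposing the action on $X$ with $\alpha^{-1}$ makes it equivariant. So we may assume that *$f$ has no shorter competitor*.

**The graphs $K_l$.** Subdivide each edge of $X$ into unit edges according to its image. Edges with trivial image are left as they are. The boundary of an unfrozen triangle lifts to a tripod in the universal cover of $Y$. So each side has a *centre*, which divides it into two *legs*, and the two legs at a corner have the same image.

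Fix an integer $l\ge1$. At each corner with legs of length $\lambda>l$, identify the initial segments of length $\lambda-l$ of the two legs. Call the far endpoints of these segments *tips*. Let $K_l$ be the quotient of $X^1$. The map $f$ factors through $K_l$, and $K_l=X^1$ for large $l$.

The *window* of an interior subdivision point $y$ of an edge is the path that $f$ reads from $y-l$ to $y+l$, cut off at the ends of the edge, with the position of $y$ recorded. Each identification matches two windows lying in the two legs at a corner. Hence *points identified in $K_l$ have the same window*. In particular, the stabilizer of the class of $y$ preserves a pair of edges of $Y$, so it is finite. Vertices of $X$ are not identified with other points.

Call the images of tips and of vertices of $X$ *nodes*. An identification at an interior point that is not a tip matches both directions at that point. So every vertex of $K_l$ other than a node has valence two. Also, every direction at a node comes from a direction at a tip or at a vertex of $X$, so there are at most $12N+2N$ orbits of such directions. We regard $K_l$ as a model whose vertices are the nodes and whose edges are the arcs between them.

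**These models are uniformly bounded.** The map $X^1\to K_l$ consists of folds, so it is surjective on fundamental groups. The boundary of an unfrozen triangle becomes freely homotopic to its *core*, the loop formed by the three subpaths of its sides within distance $l$ of their centres. Thus cores and boundaries of frozen triangles normally generate $\pi_1K_l$. Frozen edges cross boundedly many arcs, which also gives the condition on $\mathcal P$. For cores we use the following lemma, proved in §5.

**Lemma 5.** *There is a bounded $C$ with the following property. If $y$ and $y+p$, with $p>0$, are interior subdivision points of an oriented edge of $X$, and their forward directions lie in the same $\Gamma$-orbit in $K_l$, then $l\le Cp$.*

So a subpath of an edge of length at most $2l$ passes through at most $14N(2C+1)+2$ nodes, and cores cross boundedly many arcs.

**Consecutive models are close.** We get $K_l$ from $K_{l+1}$ by folding boundedly many orbits of pairs of unit edges with a common origin. Subdivide both models at the ends of these unit edges. An orbit meets the interior of an arc at most twice, so this changes the metrics by bounded factors.

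The quotient map now sends edges onto edges. The fibre over a vertex is connected by steps of length at most two. It meets boundedly many orbits, each in at most $b$ points, so it has bounded diameter. Hence $K_{l+1}\approx K_l$ uniformly, and Lemma 3 gives $X^1\approx K_1$.

**The pieces.** Take $K=K_1$, with the subgraph formed by the nodes, the cores and the images of frozen edges. Loops in this subgraph normally generate $\pi_1K$, so collapsing its components gives a tree. Its arcs have images of length at most $\max(N,2)$. This proves the first assertion.

For the second, first subdivide each edge of the tree $Y$ into three. Every competitor sends vertices of $X$, frozen edges and centres of tripods to original vertices of $Y$. So each piece maps into one of the disjoint closed unit balls about the original vertices. Its stabilizer fixes the centre of that ball. ∎

## 5. Proof of Lemma 5

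Put
$$R=12N,\qquad\varepsilon=\frac1{100R\,b!},\qquad C=4N\varepsilon^{-R-1},$$
and suppose $l>Cp$. We find a Dehn twist that gives a shorter competitor.

Say that $\gamma$ *shifts* a path in $Y$ by $t$ if it sends the $i$th edge to the $(i+t)$th whenever both exist. We use the following observation.

(∗) *If $\gamma$ and $\gamma'$ both shift by $t>0$ a path of length greater than $bt$, then $\gamma^j=\gamma'^j$ for some $1\le j\le b$.*

Indeed, the elements $\gamma^{-i}\gamma'^i$ for $0\le i\le b$ fix the first edge, so two of them coincide.

### Step 1: runs

Let $g$ send the forward direction at $y$ to that at $y+p$ in $K_l$. The window at $y+p$ is then the $g$-translate of the window at $y$. Neither is cut off, since $y$ and $y+p$ have different distances to each end of the edge. So the image of $[y-l,y+p+l]$ extends to a reduced bi-infinite path $L$ that $g$ shifts by $p$.

Call the translates of $L$ and of its reverse *lines*. A path of length greater than $bp$ extends to a line in at most one way: by (∗), a single element shifts any two such extensions by the same amount $jp\le bp$.

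A *run* is a maximal subpath of an edge of $X$ that has length greater than $2bp$ and whose image is part of a line. Distinct runs overlap in length at most $bp$, so each point lies in at most two runs. A run containing the centre of a side is *central*, and that centre cuts it into two *parts*, possibly trivial. There are at most $R$ orbits of parts, and at most $R$ orbits of oriented central runs.

By Dirichlet's simultaneous approximation theorem, there is an integer $1\le q\le\varepsilon^{-R}$ such that, for $s=l/(4q)$, the length of every part is within $\varepsilon s$ of a multiple of $s$. Our constants give
$$l\ge4s,\qquad\varepsilon s>Np.$$

### Step 2: marks and tracks

Given a run of length $d$, let $k$ be the integer nearest to $d/s$, rounding ties up. Cut the run into $k$ equal intervals and *mark* their midpoints. If $k=0$ there are no marks; in particular, frozen edges have none. Consecutive marks of a run are between $s/2$ and $3s/2$ apart. Each mark is at least $s/4$ from the ends of its run, and from all other marks on its edge.

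*The marks on the two legs at a corner match in order. Matched marks lie along the same line, and their positions differ by at most $4\varepsilon s$. The positions are equal unless both runs are central.*

To see this, first take a run in one leg that misses the centre. Its copy in the other leg is a run of the same length, so the marks are copied exactly.

Now take a run containing the centre, whose part in the leg has length within $\varepsilon s$ of $ks$. The whole run has length within $2\varepsilon s$ of a multiple of $s$. So its $j$th mark, counted from the end nearer the corner, lies at distance within $2\varepsilon s$ of $(j-\frac12)s$ from that end. Exactly the first $k$ marks lie in the leg, each more than $s/4$ from the centre. If $k\ge1$, the part is longer than $2bp$. By uniqueness of extensions, its copy is then the corresponding part of a run on the other side, to which the same description applies. This proves the claim.

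A *track* is an equivalence class of directed marks under matching. Choose a mark $m_0$ within $s$ of $y$, directed forwards, and let $\tau$ be its track.

### Step 3: a short symmetry of the track

*Some $\gamma$ shifts $L$ by an amount $0<t\le4R\varepsilon s$ and satisfies $\gamma^{b!}\tau=\tau$.*

If $g$ has finite order, take $\gamma=g$. Otherwise $L$ contains infinitely many distinct edges, so it is not a periodic sequence of edges. Being reduced, it is not its own reverse. Hence each run along $L$ has a well-defined upward direction, and each of its points has a *height*, namely its parameter on $L$. The marks of $\tau$ lie on such runs and point upwards.

**Case 1: $\tau$ has at most $R$ heights.** Then they are all within $4R\varepsilon s$ of the height of $m_0$, and so within $2s$ of the height of $y+p$. Follow a chain of identifications from $y+p$ to $gy$. Each one copies a full window of radius $l\ge4s$ from one leg to another, preserving heights. By induction, each of these windows contains a mark of $\tau$. In the last window, that mark is within $4R\varepsilon s+p<s/4$ of the mark $gm_0$, so it equals $gm_0$. Thus $g\tau=\tau$, and we take $\gamma=g$.

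**Case 2: $\tau$ has more than $R$ heights.** Count the marks along $L$ that a path in $X^1$ crosses, with sign $+$ for upward crossings and $-$ for downward ones. By Step 2 the count vanishes around every triangle. Since $X$ is simply connected, it depends only on the endpoints. Let $\nu(m)$ be the count from a base vertex to a point just below the mark $m$. Then $\nu$ is constant on $\tau$, and increases by one from each mark to the next along a run.

If $\gamma$ shifts $L$ by $t(\gamma)\in\mathbb Z$, it preserves the count, so $\chi(\gamma)=\nu(\gamma m)-\nu(m)$ is independent of $m$. Both $t$ and $\chi$ are homomorphisms to $\mathbb Z$, and $t$ has finite kernel. Therefore
$$p\,\chi(\gamma)=t(\gamma)\,\chi(g).\tag{2}$$

Height changes along $\tau$ only between central runs, and by at most $4\varepsilon s$ at a time. So $\tau$ contains $R+1$ marks on central runs, with distinct heights in an interval of length $4R\varepsilon s$. Two of them, $m$ and $m'$, lie on runs in the same oriented orbit. Thus some $\gamma$ shifts $L$ and sends $m$ to a mark on the run of $m'$.

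Since $\nu(m)=\nu(m')$, the marks $\gamma m$ and $m'$ are $|\chi(\gamma)|$ steps apart. If $\chi(\gamma)\ne0$, then
$$|t(\gamma)|\ge|\chi(\gamma)|\,s/2-4R\varepsilon s>p\,|\chi(\gamma)|,$$
which contradicts (2) because $\chi(g)$ is an integer. So $\gamma m=m'$. Hence $\gamma\tau=\tau$ and $0<|t(\gamma)|\le4R\varepsilon s$. Replace $\gamma$ by its inverse if necessary.

### Step 4: the twist

Keep only the marks of $\Gamma\tau$, with both directions. For such a directed mark $m$, some conjugate of $\gamma^{\pm1}$ shifts its line forwards by $t$. Let $a_m$ be the $b!$th power of this element. By (∗), $a_m$ does not depend on the choice. Consequently $a_{\kappa m}=\kappa a_m\kappa^{-1}$, reversing $m$ inverts $a_m$, and $a_m$ is constant on tracks. By Step 3, $a_m$ preserves the track of $m$ and shifts its line by $b!\,t\le s/25$.

Fix a vertex $o$. For $k\in\mathbb Z$ and an unmarked point $x\in X^1$, put
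$$u_k(x)=a_{m_1}^k\cdots a_{m_r}^k,$$
where $m_1,\dots,m_r$ are the directed marks crossed by a path from $o$ to $x$. The product around each triangle is trivial, so this is independent of the path. Put $\alpha_k(\kappa)=u_k(\kappa o)\kappa$. Concatenating paths gives
$$u_k(\kappa x)=\alpha_k(\kappa)\,u_k(x)\,\kappa^{-1},\tag{3}$$
so $\alpha_k$ is an endomorphism of $\Gamma$.

The function $u_k$ has the same value just before all marks of a given track. So if $x$ lies just before $m$, then $u_k(a_mx)=u_k(x)$, and (3) gives $\alpha_k(a_m)=u_k(x)a_mu_k(x)^{-1}$. Multiplying along a path, the product telescopes to
$$\alpha_k(u_j(x))=u_{j+k}(x)\,u_k(x)^{-1}.$$
Hence $\alpha_k\alpha_j=\alpha_{j+k}$, and each $\alpha_k$ is an automorphism. Since $u_k$ is constant on components of $A$, (3) shows that $\alpha_k\in\mathrm{Aut}(\Gamma,\mathcal P)$.

Delete an interval of length $b!\,t$ centred at each remaining mark, and map what is left of each edge by
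$$f'(x)=u_{-1}(x)f(x).$$
The two sides of each deleted interval join up without backtracking, because $a_m$ shifts the line by exactly $b!\,t$. For the same reason, sliding the deleted interval within the $s/4$-neighbourhood of its mark does not change the resulting path. We may therefore align the intervals at matched marks, which shows that the two legs at each corner still have the same image.

By (3), $f'$ is $\alpha_{-1}$-equivariant, and on each component of $A$ it is a translate of $f$. So it is a shorter competitor, a contradiction. ∎

## 6. Canonical paths

Let $d$ be a $\delta$-hyperbolic word metric on $\Gamma$, with $\delta$ and the number of generators bounded. Let $Y$ be the graph whose vertices are the nonempty subsets of $\Gamma$ of diameter at most $60\delta$. Two distinct subsets are adjacent if their union also has diameter at most $60\delta$. All stabilizers in $Y$ are finite.

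**Lemma 6.** *Let $\mathcal T$ be a $\Gamma$-invariant set of triples in $\Gamma$, closed under permutations, with boundedly many orbits. There is an equivariant choice of paths $\sigma(x,y)$ in $Y$ from $\{x\}$ to $\{y\}$, with $\sigma(y,x)$ the reverse of $\sigma(x,y)$, such that:*

1. *$\sigma(x,y)$ has bounded length if $d(x,y)$ is bounded;*
2. *for $(x_1,x_2,x_3)\in\mathcal T$, there are paths $\lambda_i$ and paths $\mu_{ij}$ of bounded length with $\sigma(x_i,x_j)=\lambda_i\,\mu_{ij}\,\lambda_j^{-1}$ for $i\ne j$.*

*Proof.* Put $I(x,y)=\{v:(x|y)_v\le4\delta\}$. Since $(v|y)_x=d(x,v)-(x|y)_v$, hyperbolicity at $x$ gives
$$d(v,w)\le|d(x,v)-d(x,w)|+10\delta\qquad(v,w\in I(x,y)).\tag{4}$$

Put $\rho(g,h)=2^{-(g|h)_1/(2\delta)}$. We use the usual chain inequality of Frink:
$$\rho(g_0,g_k)\le2\sum_{i=1}^k\rho(g_{i-1},g_i)\qquad(k\ge1).\tag{5}$$
To prove it, choose a step such that the sums before and after it are each at most half the total. Apply induction to these two portions, and use $\rho(g,h)\le2\max\{\rho(g,g'),\rho(g',h'),\rho(h',h)\}$.

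**Cylinders.** Let $r\ge6\delta$. *Link* $v^{-1}y$ to $v^{-1}z$ whenever $(x,y,z)\in\mathcal T$, $v\in I(x,y)$ and $(y|z)_v\ge r$. Triples in the same orbit give the same links.

For such $v$, hyperbolicity gives $(x|z)_v\le5\delta$, and we have the identity
$$d(x,v)=(y|z)_x-(y|z)_v+(x|y)_v+(x|z)_v.$$
So by (4), for a fixed triple, the points $v$ with a given value of $(y|z)_v$ form a set of diameter at most $19\delta$. The sum of $\rho$ over all links is therefore at most a bounded multiple of $\sum_{j\ge2r}2^{-j/(4\delta)}$. Fix a bounded $r$ making it at most $1/16$.

Choose a representative in each class of the equivalence relation generated by the links, and write $[g]$ for the representative of $g$. By (5), either $[g]=g$ or $(g|[g])_1\ge6\delta$. Define
$$C(x,y)=\{v:([v^{-1}x]\,|\,[v^{-1}y])_1\le2\delta\}.$$
This is symmetric and equivariant. By two applications of hyperbolicity, $C(x,y)$ contains every geodesic from $x$ to $y$ and is contained in $I(x,y)$.

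Let $(x,y,z)\in\mathcal T$ and $d(x,v)\le(y|z)_x-r$. Then $(y|z)_v\ge r$. If $v$ lies in $C(x,y)$ or $C(x,z)$, it follows that $v^{-1}y$ and $v^{-1}z$ are linked, so $v$ lies in both. Thus
$$C(x,y)\text{ and }C(x,z)\text{ agree on the ball }B\big(x,(y|z)_x-r\big).\tag{6}$$

**Slices.** For $v\in C(x,y)$, define $h_{xy}(v)$ as a sum over $w\in C(x,y)$. The point $w$ contributes $1$ if $d(v,w)\le20\delta$. Otherwise it contributes $2$ if $d(x,w)<d(x,v)$, and $0$ if not. Comparing contributions shows that
$$d(x,v')>d(x,v)+20\delta\quad\Longrightarrow\quad h_{xy}(v')>h_{xy}(v).\tag{7}$$
On $C(x,y)$, the function $d(x,\cdot)+d(y,\cdot)$ varies by at most $8\delta$. With (4), this gives $h_{xy}+h_{yx}=2|C(x,y)|$.

The *slices* are the nonempty level sets of $h_{xy}$, in increasing order. Since $C(x,y)$ contains a geodesic, (7) shows that $d(x,\cdot)$ varies by at most $40\delta+1$ on a slice or on two consecutive slices. By (4), their union has diameter at most $60\delta$. The first slice lies within $20\delta$ of $x$, and the last within $20\delta$ of $y$.

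Let $\sigma(x,y)$ go from $\{x\}$ through the slices to $\{y\}$, ignoring repetitions. Equivariance, symmetry and assertion 1 follow.

Let $(x,y,z)\in\mathcal T$ and $r_x=(y|z)_x-r-40\delta$. By (6), $h_{xy}$ and $h_{xz}$ agree on $B(x,r_x+20\delta)$. By (7), this ball contains every slice up to the last one that meets $B(x,r_x)$. So these slices form a common initial path $\lambda_x$ of $\sigma(x,y)$ and $\sigma(x,z)$, which is trivial if $r_x<0$. Define $\lambda_y$ and $\lambda_z$ likewise.

Since $(y|z)_x+(x|z)_y=d(x,y)$, the paths $\lambda_x$ and $\lambda_y$ share no slice. On the remaining slices of $\sigma(x,y)$, the function $d(x,\cdot)$ is within $r+48\delta$ of $(y|z)_x$. By (4), there are boundedly many of them. ∎

## 7. Splittings over finite groups

Proposition 4 controls the pieces of a split model. The next lemma deals with the edges between them. An infinite group stabilizes at most one piece, because the associated tree has finite edge stabilizers.

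**Lemma 7.** *Let $K,K'$ be split models with bounded hyperbolicity constants, in which the same infinite groups occur as stabilizers of pieces. Suppose there is a bounded $C$ such that, for each such group $V$, its pieces $Z_V,Z'_V$ contain vertices $z,z'$ with*
$$d(z',\gamma z')\le C\,d(z,\gamma z)+C\qquad(\gamma\in V).$$
*Then $K\preceq K'$.*

*Proof.* Subdivide the edges outside the pieces, so that the associated trees $T,T'$ have no inversions. These trees have the same elliptic subgroups. Each piece is a convex retract of its model. So it has bounded hyperbolicity constant, and its fundamental group is normally generated by bounded loops.

Let $U$ be any $\Gamma$-tree as in (F3) with these elliptic subgroups and boundedly many orbits of edges. Its infinite vertex stabilizers are the maximal infinite elliptic subgroups, that is, the groups $V$. Build a graph $M(U)$ as follows.

- Replace the vertex with stabilizer $V$ by $Z_V$. Keep the other vertices as one-point pieces.
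- For one edge $e$ in each orbit, choose in each of the two adjacent pieces a vertex that $\Gamma_e$ moves boundedly, using (F2). Attach a $\Gamma$-orbit of edges joining these two vertices.

The edges lying over a given edge of $U$ have boundedly close endpoints. So bounded loops normally generate $\pi_1M(U)$. A tuple of $\mathcal P$ generating an infinite group moves a vertex of some $Z_V$ boundedly. A tuple generating a finite group preserves a piece, and (F2) applies. Thus $M(U)$ is a bounded model.

*Different choices of attaching vertices give $\approx$-equivalent models.* Move an attaching vertex one step at a time along a geodesic to its new position. By (F2), all intermediate models are uniformly bounded. Each step changes distances by a factor of at most two, so Lemma 3 applies.

*An elementary collapse $U\to\bar U$ gives $M(U)\approx M(\bar U)$.* Let $e=[w,v]$ be collapsed, with $\Gamma_w=\Gamma_e$, and let $z_e$ be its attaching vertex in the piece of $v$. The other edges at $w$ have stabilizers contained in $\Gamma_e$, so in $M(\bar U)$ we may attach them at $z_e$. The two models then differ only by moving ends of edges a bounded distance and deleting the orbits of $w$ and of the edges over $e$.

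Collapse $T$ and $T'$ to reduced trees and connect these by (F3). The number of orbits of edges stays bounded, so Lemma 3 gives $M(T)\approx M(T')$. Pieces with finite stabilizer have bounded diameter, so $K\approx M(T)$. Likewise $K'\approx M'(T')$, where $M'$ is built from the pieces $Z'_V$.

Finally, take one $V$ in each conjugacy class. By hypothesis, the rule $\gamma z\mapsto\gamma z'$ extends to maps between corresponding pieces that are Lipschitz and $\Gamma$-equivariant up to bounded errors. Use the images of the attaching vertices of $M(T')$ as those of $M'(T')$. The maps then extend over the connecting edges, giving $M(T')\preceq M'(T')$. ∎

## 8. Proof of Theorem 2

Identify $G$ and $H$ with one group $\Gamma$ by an isomorphism respecting the peripheral structures. The two Cayley graphs $K_G$ and $K_H$ are bounded models for $(\Gamma,\mathcal P)$. Let $d$ be the word metric of $H$. We first show that $K_G\preceq K_H$.

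A presentation with peripheral words gives a pair $(X,A)$ as in §4, in the following way. Start with the presentation complex. For each tuple, add a new vertex joined to the base vertex by an edge. For each entry, add a frozen loop at the new vertex and a 2-cell identifying this loop with the given word. Triangulate each 2-cell by coning, freeze all vertices, and pass to the universal cover. For bounded data, $X^1$ is $\approx$-equivalent to the Cayley graph.

**Zipping $G$.** Take this complex for $(G,\mathcal P)$. Map its vertices equivariantly to $\Gamma$, sending the vertex of each tuple to a point that the tuple moves a bounded $d$-distance. Apply Lemma 6 to the vertex triples of the triangles, and map the edges to $Y$ by $\sigma$.

Inside each triangle put a smaller frozen triangle whose sides map to the paths $\mu_{ij}$. Join its corners to the old ones by edges mapping to the $\lambda_i$. The three quadrilaterals so formed have null-homotopic images. Cut each by a diagonal, and reduce the images of all edges. This is a system.

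Proposition 4 gives a split model $K\approx K_G$, with associated tree $T$. For one piece $Z_V$ in each orbit with infinite stabilizer $V$, choose a vertex $z$. As in (1), $V$ has a generating tuple $S_V$ of bounded size that moves $z$ boundedly in $Z_V$, with
$$|\gamma|_{S_V}\le d_K(z,\gamma z)+1\qquad(\gamma\in V).\tag{8}$$
The tuple $S_V$ moves the image of $z$ boundedly in $Y$, so it moves some point of $(\Gamma,d)$ boundedly. It is therefore conjugate to a tuple of bounded words in the generators of $H$. Let $\mathcal P'$ consist of $\mathcal P$ and the tuples $S_V$.

**Zipping $H$.** Form the complex for $(H,\mathcal P')$, using bounded words for conjugates of the tuples. Every tuple of $\mathcal P'$ fixes a vertex of $T$. So the 1-skeleton maps equivariantly to $T$, with frozen edges going to vertices and all other edges to geodesics. This is again a system.

Proposition 4 gives a split model $K'\approx K_H$ for $\mathcal P'$, and hence for $\mathcal P$, in which the stabilizer of each piece fixes a vertex of $T$. Conversely, each $S_V$ moves a vertex $z'$ boundedly within a piece of $K'$. So $K$ and $K'$ have the same infinite stabilizers of pieces, and (8) gives the inequality required in Lemma 7. By (F1), both models have bounded hyperbolicity constants. Therefore
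$$K_G\approx K\preceq K'\approx K_H.$$

This says that *some isomorphism $\varphi:(G,\mathcal P)\to(H,\mathcal Q)$ sends the generators of $G$ to words of bounded length.*

**The inverse.** Let $S$ be the generating tuple of $G$. Apply the statement just proved to $H$ with the single peripheral tuple $\varphi(S)$, and $G$ with the single peripheral tuple $S$. These data are bounded, and $\varphi^{-1}$ is an isomorphism between them. We obtain an isomorphism $\psi:H\to G$ of bounded length with $\psi\varphi(S)$ conjugate to $S$.

By §2, the conjugator can be taken bounded. So $\varphi^{-1}$ is $\psi$ followed by conjugation by a bounded element, and it too has bounded length. This proves Theorem 2, and with it Theorem 1. ∎
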